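\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{\indent Theorem}
\newtheorem{lemma}[theorem]{\indent Lemma}
\newtheorem{corollary}[theorem]{\indent Corollary}
\newtheorem{example}{\indent Example}
\theoremstyle{remark}
\newtheorem{remark}{\indent Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\Emph}[1]{\textbf{\emph{#1}}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\mean}[1]{\left\langle #1 \right\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}

\title{On Nearly Moore Graphs: A Power Gap\\ for Every Large Diameter and Girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

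\begin{abstract}
The Moore bound~$M$ is an upper bound on the order of a graph with given degree and diameter, and a lower bound on the order of a graph with given degree and girth. For a fixed degree and no symmetry assumption, the published improvements of these bounds are additive constants. In this paper, both bounds are improved by a power of~$M$. It will be proved that for every fixed $d \ge 3$, a graph of maximum degree~$d$ and large diameter has at most $M - M^{\kappa_d - o(1)}$ vertices, and a graph of minimum degree~$d$ and large girth, odd or even, has at least $M + M^{\kappa_d - o(1)}$ vertices. The exponent is explicit: $\kappa_3 = 0.3207\ldots$, and $\kappa_d > 1/3$ for $d \ge 4$. The bipartite Moore bound is improved in the same way. The proof starts from an over-covering identity, as in the theory of nearly perfect covering codes, and ends with an auxiliary polynomial in two variables.
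\end{abstract}

\section{Introduction}
\label{sec:intro}

Moore graphs play in graph theory the role that perfect codes play in coding theory. They attain a simple counting bound, and for most parameters they do not exist. How closely the bound can be approached is a central question in both the degree/diameter problem~\cite{MiSi13} and the cage problem~\cite{ExJa13}. We study this question when the degree is fixed.

Graphs are finite and simple, and $n$ denotes the number of vertices. Throughout, $d \ge 3$ is a fixed integer and $q \triangleq d-1$. Asymptotic notation refers to $D \to \infty$, and the implied constants may depend on any parameter that is held fixed. In the $d$-regular tree, the number of vertices within distance~$D$ of a vertex is
\begin{equation}
\label{eq:M1}
M_1(D) \triangleq 1 + d \sum_{j=0}^{D-1} q^j~,
\end{equation}
and the number of vertices within distance~$D$ of an edge (that is, of at least one of its ends) is
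\begin{equation}
\label{eq:M0}
M_0(D) \triangleq 2 \sum_{j=0}^{D} q^j~.
\end{equation}
A comparison with these trees gives the four \Emph{Moore bounds} in Table~\ref{tab:types}. For a graph of one of the four types we write $M = M_s(D)$, with $s$ as in the table, and we call
\[
\delta \triangleq \abs{n - M}
\]
the \Emph{gap} of the graph. The gap is known as the \Emph{defect} in Types~I and~II, and as the \Emph{excess} in Types~III and~IV. A graph with $\delta < q^{D/2}$ will be called a \Emph{nearly Moore graph}.

\begin{table}[hbt]
\caption{The four Moore bounds.}
\label{tab:types}
\normalsize
\centering
\begin{tabular}{clcc}
\hline\hline
Type & Hypothesis & $s$ & Bound \\
\hline
I & maximum degree $\le d$, diameter $\le D$ & $1$ & $n \le M$ \\
II & bipartite, maximum degree $\le d$, diameter $\le D+1$ & $0$ & $n \le M$ \\
III & minimum degree $\ge d$, girth $\ge 2D+1$ & $1$ & $n \ge M$ \\
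IV & minimum degree $\ge d$, girth $\ge 2D+2$ & $0$ & $n \ge M$ \\
\hline\hline
\end{tabular}
\end{table}

Gap~$0$ was ruled out for $s=1$ and $D \ge 3$ by Bannai and Ito~\cite{BaIt73} and by Damerell~\cite{Dam73}, and for $s=0$ and $D \ge 6$ by Feit and Higman~\cite{FeHi64}. Other small gaps were considered in~\cite{BaIt81}, \cite{BiIt80}, \cite{DePi10}, \cite{FMP10}. Bollob\'as~\cite{Bol78} asked whether the excess of the extremal graphs is bounded, and Bermond and Bollob\'as~\cite{BeBo81} asked the same about the defect. For vertex-transitive graphs, unboundedness was proved in~\cite{Big82}, \cite{EJMS19}. Both questions were recently answered by Garbe~\cite{Gar26}, who improved the Moore bound for girths~$7$ and~$11$ and for diameters~$3$ and~$5$, when the degree grows. In the other direction, Cames van Batenburg and Korsky~\cite{CaKo26} showed that defect $o(M)$ is attainable for every fixed diameter and growing degree. These two results do not apply to a fixed degree. There, as far as we know, no lower bound on the gap of an arbitrary graph beyond a small constant has been published.

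In this work, we prove that for every fixed $d \ge 3$ and for all four types,
\begin{equation}
\label{eq:main}
\delta \ge M^{\kappa_d - o(1)}~,
\end{equation}
where
\begin{equation}
\label{eq:kappa}
\kappa_d \triangleq 1 - \frac{q+1}{3q+1}
\left( 2 + (q-1)^2 \log_q \left( 1 - q^{-2} \right) \right)~.
\end{equation}

\begin{example}
For cubic graphs, $\kappa_3 = 1 - \frac{3}{7} \log_2 3 = 0.3207\ldots$. Thus, for every sufficiently large~$D$, a cubic graph of diameter~$D$ satisfies
\[
n \le 3 \cdot 2^D - 2 - 2^{0.32 D}~,
\]
and a cubic graph of girth $2D+1$ satisfies
\[
n \ge 3 \cdot 2^D - 2 + 2^{0.32 D}~.
\]
The next two exponents are $\kappa_4 = 0.3715\ldots$ and $\kappa_5 = 0.3919\ldots$.\qed
\end{example}

Our starting point is the treatment of nearly perfect covering codes by Boruchovsky, Etzion, and Roth~\cite{BER25}, which builds on the work of van Wee~\cite{vWee88} and Struik~\cite{Str94}. They determine the over-covering of each ball, turn this local count into a polynomial identity, and deduce that the nontrivial part of the transform of the code is supported on the zeros of that polynomial. The same plan makes sense for a $d$-regular graph. The preimages of a vertex in the $d$-regular tree form a code, and the bounds of Types~I and~III are the sphere-covering and sphere-packing bounds for this code. In our case the over-covering is only bounded, so the spectrum is only forced to be close to the zeros. Most of the work goes into showing that algebraic integers with the required distribution cannot be that close.

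In Section~\ref{sec:struct}, we derive the over-covering identity and bound the second moment of the over-covering. In Section~\ref{sec:distribution}, we translate these facts into properties of the eigenvalue distribution. An auxiliary polynomial which is small at the eigenvalues is constructed in Section~\ref{sec:construct}. In Section~\ref{sec:zeros}, we bound its zeros and prove~(\ref{eq:main}). Section~\ref{sec:conclude} lists some questions that remain open.

\section{Structure of Nearly Moore Graphs}
\label{sec:struct}

This section contains the combinatorial part of the proof. Here $\Gamma$ is a nearly Moore graph and $D$ is sufficiently large. The last claim of the first lemma was proved for excess at most $d-2$ by Biggs and Ito~\cite{BiIt80}.

\begin{lemma}
\label{lem:regular}
The graph $\Gamma$ is connected and $d$-regular. If $s=0$, then it is bipartite.
\end{lemma}

\begin{proof}
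Suppose that a vertex has degree other than~$d$. Carry out the count that gives the Moore bound from this vertex (if $s=1$) or from an edge incident with it (if $s=0$). A whole branch of the tree is lost in Types~I and~II, and is gained in Types~III and~IV. Hence $\delta \ge q^{D-1}$, a contradiction. Connectivity is clear in Types~I and~II. In the other two types, it holds since each component has at least $M > n/2$ vertices.

It remains to show that a graph of Type~IV is bipartite. Call a vertex and an edge \Emph{far} if their distance exceeds~$D$. By the girth condition, each vertex is within distance~$D$ of exactly $d(1+q+\cdots+q^D) = dM/2$ edges, so it is far from $d\delta/2$ edges. The vertices within distance~$D$ of a given edge are spanned by a tree of diameter $2D+1$. They induce a bipartite graph, since an edge inside a color class of this tree would close a cycle of length at most $2D+1$. Therefore, every odd cycle contains a vertex that is far from the given edge.

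Every ball of radius $D+1$ has more than $n/2$ vertices, so the diameter is at most $2D+2$. If $\Gamma$ has an odd cycle, then it has one of length at most $4D+5$. Each of the $dn/2$ edges is far from a vertex of this cycle, which gives $n \le (4D+5)\delta$. This is impossible for large~$D$.
\end{proof}

Let $A$ be the adjacency matrix of~$\Gamma$. Define polynomials by $H_{-1} = 0$, $H_0 = 1$, and
\[
H_{k+1}(x) = x H_k(x) - q H_{k-1}(x)~,
\]
and let $F_0 = 1$ and $F_k = H_k - H_{k-2}$ for $k \ge 1$. By a \Emph{walk} we will always mean a non-backtracking walk. It is well known that the entries of $F_k(A)$ count the walks of length~$k$. Also,
\begin{equation}
\label{eq:Hk}
H_k(z+z') = \sum_{j=0}^{k} z^j (z')^{k-j} \qquad \text{whenever } zz' = q~.
\end{equation}
Set
\[
P \triangleq H_D + s H_{D-1}~.
\]
Thus $P = F_0 + F_1 + \cdots + F_D$ if $s=1$, and $P = F_D + F_{D-2} + \cdots$ if $s=0$. If $s=1$, let $J$ be the all-one matrix. If $s=0$, let $J$ be the $0$--$1$ matrix that marks the pairs of vertices whose distance has the parity of~$D$.

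In Types~I and~II we have $P(A) \ge J$ entrywise, and in Types~III and~IV we have $P(A) \le J$. Hence
\begin{equation}
\label{eq:identity}
P(A) = J \pm B~,
\end{equation}
where $B$ is a symmetric nonnegative integer matrix whose row sums are~$\delta$ (if $s=1$) or $\delta/2$ (if $s=0$). In the first two types, $B$ records the \Emph{over-covering}, namely, the number of additional walks that join two vertices. In the other two types, it is a $0$--$1$ matrix that marks the uncovered pairs. Identities of this form are standard in the study of small gaps~\cite{BaIt81}, \cite{BiIt80}, \cite{DePi10}.

The eigenvalues of~$A$ other than $\pm d$ will be called \Emph{nontrivial}. Counted with multiplicity, there are at least $n-2$ of them. The link between a small defect and the Ramanujan property in the next corollary is due to Filipovski and Jajcay~\cite{FiJa21}.

\begin{corollary}
\label{cor:ramanujan}
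Every nontrivial eigenvalue~$\lambda$ satisfies $\abs{\lambda} < 2\sqrt{q}$. Moreover, $\sum_\lambda P(\lambda)^2 \le \tr B^2$, where the sum is over the nontrivial eigenvalues with their multiplicities.
\end{corollary}

\begin{proof}
The matrix $J$ annihilates the eigenvectors of nontrivial eigenvalues. By~(\ref{eq:identity}), these are eigenvectors of~$B$ with eigenvalues $\pm P(\lambda)$. This proves the second claim and shows that $\abs{P(\lambda)} \le \delta$.

If $\abs{\lambda} \ge 2\sqrt{q}$, then $\lambda = z+z'$ with $z,z'$ real and $zz' = q$. From~(\ref{eq:Hk}) we get $\abs{H_D(\lambda)} \ge \sqrt{q} \abs{H_{D-1}(\lambda)}$ and $\abs{H_D(\lambda)} \ge (D+1) q^{D/2}$. Thus,
\[
\abs{P(\lambda)} \ge (1 - q^{-1/2})(D+1) q^{D/2} > \delta~,
\]
a contradiction.
\end{proof}

The row sums alone give $\tr B^2 \le n\delta^2$. The next theorem shows that the over-covering is spread out, which doubles the exponent that we finally obtain.

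\begin{theorem}
\label{thm:moment}
The girth of $\Gamma$ is at least $D/2 - 1$, and $\tr B^2 = O(n D^6 \delta)$.
\end{theorem}

\begin{proof}
Both claims are immediate in Types~III and~IV, so let $\Gamma$ be of Type~I or~II. Fix a vertex~$v$. For $0 \le j \le D$, let $f_j(w)$ be the number of walks of length~$j$ from~$v$ to~$w$, and let
\[
S_j \triangleq \{ w ~:~ f_j(w) \ge 2 \}~.
\]
For $w \in S_D$ we have $f_D(w) \le 2(f_D(w)-1) \le 2B(v,w)$. Hence, at most $2\delta$ walks of length~$D$ from~$v$ end in~$S_D$. If $j<D$ and $w \in S_j$, then two distinct walks of length~$j$ from~$v$ to~$w$ have at least $(q-1)q^{D-j-1} \ge q^{D-j}/2$ common continuations to length~$D$. All the extended walks end in~$S_D$, and different vertices~$w$ yield different walks. Therefore,
\begin{equation}
\label{eq:Sj}
\abs{S_j} \le 2\delta q^{j-D}~, \qquad 0 \le j \le D~.
\end{equation}
A cycle of length~$j \le D$ through~$v$ can be traversed in two directions, so it puts $v$ in~$S_j$. Since $v$ is arbitrary, the claim on the girth follows from~(\ref{eq:Sj}).

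Next, consider a walk of length $\ell \le D$ from~$v$ that ends in~$S_\ell$, and let $j$ be the first time at which its position lies in~$S_j$. Its position at time $j-1$ is outside $S_{j-1}$, and therefore determines the first $j-1$ steps. So, given the position at time~$j$, there are at most $d$ choices for the first $j$ steps. It follows that, entrywise,
\begin{equation}
\label{eq:first}
f_\ell \cdot \one_{S_\ell} \le d \sum_{j=1}^{\ell} F_{\ell-j}(A) \one_{S_j}~.
\end{equation}
By~(\ref{eq:Hk}) and Corollary~\ref{cor:ramanujan}, we have $\abs{F_k(\lambda)} \le 2(k+1)q^{k/2}$ for nontrivial~$\lambda$, while $\abs{F_k(\pm d)} \le 2q^k$. The projection of $\one_{S_j}$ on the eigenspaces of $\pm d$ has Euclidean norm at most $\abs{S_j} \sqrt{2/n}$. By~(\ref{eq:Sj}),
\[
\| F_{\ell-j}(A) \one_{S_j} \|
= O\left( D q^{(D-j)/2} \abs{S_j}^{1/2} + q^{D-j} \abs{S_j} n^{-1/2} \right)
= O( D \sqrt{\delta} )~.
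\]
Finally, $B(v,w) \le D+1 + \sum_{\ell \le D} f_\ell(w) \one_{S_\ell}(w)$, and row~$v$ of~$B$ has at most $\delta$ nonzero entries. By~(\ref{eq:first}), the norm of this row is $O(D^3 \sqrt{\delta})$.
\end{proof}

\section{Eigenvalue Distribution of Nearly Moore Graphs}
\label{sec:distribution}

We now extract three properties of the spectrum, which are all that the later sections need to know about the graph. The facts on algebraic numbers that we use are collected in Section~\ref{sec:background}; see~\cite{BoGu06} for details.

\subsection{Definitions and background}
\label{sec:background}

For a $2\pi$-periodic function~$f$, write $\mean{f} = \frac{1}{2\pi} \int_0^{2\pi} f(\theta)\, d\theta$. Under the substitution $\lambda = 2\sqrt{q} \cos\theta$, the \Emph{Kesten--McKay law}~\cite{McK81} has the density
\[
\rho(\theta) \triangleq \frac{2dq \sin^2\theta}{d^2 - 4q\cos^2\theta}
= 1 + 2\sum_{k \ge 1} \rho_k \cos k\theta
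\]
with respect to $d\theta/2\pi$. Here $\rho_k = 0$ for odd~$k$, and $\rho_k = -\frac{1}{2}(q-1) q^{-k/2}$ for even~$k$. Note that $\rho(0) = \rho(\pi) = 0$, and that
\begin{equation}
\label{eq:rho}
\mean{\rho^2} = \frac{3q+1}{2(q+1)}~, \qquad
\sum_{k \ge 1} \frac{\rho_k^2}{k} = -\frac{(q-1)^2}{8} \ln(1-q^{-2})~.
\end{equation}

The absolute logarithmic \Emph{height} of a nonzero algebraic number~$\xi$ is denoted by $\hgt(\xi)$. It satisfies $\hgt(\xi^k) = \abs{k} \hgt(\xi)$ and $\hgt(\xi\xi') \le \hgt(\xi) + \hgt(\xi')$. If $\alpha$ and $\beta$ are nonzero algebraic integers all of whose conjugates have modulus at most~$R$, then $\hgt(\alpha/\beta) \le \ln R$. We will need the following case of Bilu's equidistribution theorem.

\begin{theorem}[\cite{Bil97}]
\label{thm:bilu}
Let $\xi_1, \xi_2, \ldots$ be distinct algebraic numbers, all of whose conjugates lie on the unit circle, such that $\hgt(\xi_j) \to 0$. Then for every $k \ge 1$, the average of the $k$th powers of the conjugates of~$\xi_j$ tends to~$0$.
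\end{theorem}

For $z = \sqrt{q}\, e^{\ii\theta}$ and $s \in \{0,1\}$, define
\[
X(z) \triangleq e^{\ii\theta}~, \qquad
Y(z) \triangleq \frac{z+s}{\bar{z}+s}~, \qquad
W(z) \triangleq X(z)^{2D}\, Y(z) = \frac{z^D (z+s)}{\bar{z}^D (\bar{z}+s)}~.
\]
Since $\bar{z} = q/z$, both $Y(z)$ and $W(z)$ are rational functions of~$z$ over~$\mathbb{Q}$.

Fix $s$ and $\tau > 0$. A sequence of probability measures $\mu = \mu_D$, indexed by infinitely many values of~$D$, will be called \Emph{$\tau$-admissible} if it has the following properties.
\begin{itemize}
\item[(A1)]
The support $\cZ$ of~$\mu$ is a finite set of algebraic integers of modulus~$\sqrt{q}$, and $\mu$ is invariant under Galois conjugation over~$\mathbb{Q}$.
\item[(A2)]
The distribution of $\theta = \arg z$ under~$\mu$ converges weakly to $\rho(\theta)\, d\theta/2\pi$.
\item[(A3)]
$\int \abs{W(z) - 1}\, d\mu \le e^{-\tau D}$ for all large~$D$.
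\end{itemize}

\subsection{Admissibility of the eigenvalue distribution}

Given a nearly Moore graph~$\Gamma$, let $\mu_\Gamma$ be the uniform measure on the multiset of roots of
\begin{equation}
\label{eq:poly}
\prod_{\lambda} (z^2 - \lambda z + q)~,
\end{equation}
where $\lambda$ ranges over the nontrivial eigenvalues with their multiplicities.

\begin{theorem}
\label{thm:admissible}
Let $0 < \kappa < 1/2$, and suppose that for infinitely many~$D$ there is a graph~$\Gamma$ of a given type with $\delta \le M^\kappa$. Then the measures~$\mu_\Gamma$, for large~$D$, form a $\tau$-admissible sequence whenever $0 < \tau < \frac{1}{2}(1-\kappa) \ln q$.
\end{theorem}

\begin{proof}
Since $M = O(q^D)$, these graphs are nearly Moore graphs for large~$D$. The polynomial~(\ref{eq:poly}) is monic with integer coefficients, and its roots have modulus~$\sqrt{q}$ by Corollary~\ref{cor:ramanujan}. This proves~(A1).

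Fix $k \ge 1$. By Theorem~\ref{thm:moment}, the girth eventually exceeds~$k$. Then for $0 \le j \le k$, the trace of $H_j(A)$ is $n$ if $j$ is even and $0$ if $j$ is odd. By~(\ref{eq:Hk}),
\[
2q^{k/2} \cos k\theta = H_k(\lambda) - qH_{k-2}(\lambda)~.
\]
The eigenvalues $\pm d$ contribute $O(1)$ to the traces, so $\int \cos k\theta \, d\mu_\Gamma \to \rho_k$. As $\mu_\Gamma$ is invariant under $\theta \mapsto -\theta$, we get~(A2).

Again by~(\ref{eq:Hk}), we have $(z-\bar{z}) P(\lambda) = z^D(z+s) - \bar{z}^D(\bar{z}+s)$, and hence
\[
\abs{W(z) - 1} \le \frac{2\sqrt{q}}{\sqrt{q}-1} \cdot q^{-D/2} \abs{P(\lambda)}~.
\]
Corollary~\ref{cor:ramanujan}, Theorem~\ref{thm:moment}, and the Cauchy--Schwarz inequality give
\[
\int \abs{W(z)-1}\, d\mu_\Gamma = O\left( D^3 q^{-(1-\kappa)D/2} \right)~,
\]
which implies~(A3).
\end{proof}

\section{Construction of an Auxiliary Polynomial}
\label{sec:construct}

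To bound $\tau$, we will produce nonzero algebraic integers whose conjugates are too small on average. It is classical that logarithmic energy restricts the distribution of algebraic integers, and that Minkowski's theorem supplies the relevant integer polynomials (see Smith~\cite{Smi24}). The difficulty here is that such a polynomial has degree a large multiple of~$D$, while the graph may have only $O(D)$ distinct eigenvalues. The polynomial could then vanish at all of them.

We therefore treat $X$ and $Y$ as independent variables, and make the polynomial small along the whole curve $X^{2D} Y = 1$ in the torus $\abs{X} = \abs{Y} = 1$. Its derivatives along this curve will be small as well, and they cannot all vanish at many points. This use of derivatives and of a zero estimate follows Gel'fond's method in transcendence theory (see~\cite{Wal00}).

Fix $\tau > 0$ and let $\varepsilon \triangleq e^{-\tau D}$. Define the \Emph{potential}
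\[
U(\theta) \triangleq -\sum_{k \ge 1} \frac{\rho_k}{k} \cos k\theta - \frac{\tau}{2}\, \rho(\theta)~,
\]
which is continuous and even, and the \Emph{energy}
\begin{equation}
\label{eq:E}
E \triangleq \mean{U\rho} = -\sum_{k \ge 1} \frac{\rho_k^2}{k} - \frac{\tau}{2} \mean{\rho^2}~.
\end{equation}
A \Emph{grid} is a set of $2D$ equally spaced points in $\mathbb{R}/2\pi\mathbb{Z}$.

\begin{lemma}
\label{lem:vandermonde}
Fix a positive integer~$K$ and let $N = 2KD+1$. Let $\theta_1, \ldots, \theta_N$ be distinct points of $\mathbb{R}/2\pi\mathbb{Z}$, each within $\varepsilon/2$ of a given grid, and let $\nu$ be the uniform measure on them. Then
\[
\frac{1}{N^2} \sum_{a \ne b} \ln \abs{e^{\ii\theta_a} - e^{\ii\theta_b}}
\le 2\int U\, d\nu - E + \frac{\tau}{2K} + o(1)~,
\]
uniformly in the grid and in the points.
\end{lemma}

\begin{proof}
Fix $0<r<1$ and let
\[
g_r(\theta) \triangleq \ln\abs{1 - re^{\ii\theta}} = -\sum_{k \ge 1} \frac{r^k}{k} \cos k\theta~.
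\]
Since $\abs{1-re^{\ii\theta}}^2 = (1-r)^2 + r\abs{1-e^{\ii\theta}}^2$, each summand in the lemma is at most $g_r(\theta_a - \theta_b) - \frac{1}{2}\ln r$. If $\theta_a$ and $\theta_b$ are near the same grid point, then the summand is at most
\[
-\tau D \le g_r(\theta_a-\theta_b) - \ln(1-r) - \tau D~.
\]
Let $N_c$ be the number of points near the grid point~$c$, and let $R = \sum_c N_c(N_c-1)$. Adding and subtracting the terms with $a=b$, we find that the left-hand side in the lemma is at most
\begin{equation}
\label{eq:split}
\frac{1}{N^2} \sum_{a,b} g_r(\theta_a - \theta_b) - \frac{\ln r}{2}
- \bigl(\tau - o(1)\bigr) \frac{DR}{N^2} + o(1)~.
\end{equation}

Write $\nu_k = \int e^{\ii k\theta} d\nu$. The first term in~(\ref{eq:split}) is
\[
-\sum_{k \ge 1} \frac{r^k}{k} \abs{\nu_k}^2
\le -\sum_{k \ge 1} \frac{r^k}{k} \left( 2\rho_k \operatorname{Re} \nu_k - \rho_k^2 \right)~.
\]
For the third term, we sum the inequalities $N_c^2 \ge 2K\rho(c) N_c - K^2\rho(c)^2$ over the grid. As $\rho$ is continuous, this gives
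\[
\frac{DR}{N^2} \ge \int \rho\, d\nu - \frac{1}{2}\mean{\rho^2} - \frac{1}{2K} - o(1)~.
\]
Substitute these two bounds in~(\ref{eq:split}) and let $r \to 1$. The convergence in~$r$ is uniform in~$\nu$, because $\abs{\nu_k} \le 1$ and $\sum_k \abs{\rho_k} < \infty$.
\end{proof}

The proof of the next theorem reduces a determinant in two variables to Lemma~\ref{lem:vandermonde}. It does so by the familiar device of embedding a banded block Toeplitz matrix in a block circulant one.

\begin{theorem}
\label{thm:auxiliary}
For every $\eta>0$ there are positive integers $K$ and~$L$, and a positive trigonometric polynomial~$h$ with $\abs{\ln h + 2U} \le \eta$, such that the following holds for all large~$D$. With $m = KD$, there is a nonzero Laurent polynomial
\begin{equation}
\label{eq:Phi}
\Phi(X,Y) = \sum_{j=-m}^{m} \sum_{b=0}^{L-1} c_{j,b}\, q^{\abs{j}/2} X^j Y^b~,
\qquad c_{j,b} \in \mathbb{Z}~,
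\end{equation}
such that for all $\theta \in \mathbb{R}$ and $W \in \mathbb{C}$,
\begin{equation}
\label{eq:small}
\abs{\Phi(e^{\ii\theta}, We^{-2\ii D\theta})}\, h(\theta)^m
\le e^{m \left( \frac{1}{4}\ln q - E + 4\eta \right)}
\max\left\{ 1, \frac{\abs{W-1}}{\varepsilon} \right\}^L .
\end{equation}
\end{theorem}

\begin{proof}
Choose $K$ with $\tau/(2K) \le \eta$, and put $N = 2m+1$. By approximating $e^{-2U}$ uniformly, choose a positive even trigonometric polynomial~$h$ with $\abs{\ln h + 2U} \le \eta$. Let $t$ be its degree, and set
\[
L_0 \triangleq K(t+1)~, \qquad C \triangleq \tau + \max\abs{\ln h} + 1~.
\]
Then fix $L \ge K$ so large that
\begin{equation}
\label{eq:L}
\frac{L_0}{L} \left( \abs{E} + 2\eta + C \right) < \eta~.
\end{equation}
Let $\cW \triangleq \{ e^{\ii k\varepsilon} : k \in \mathbb{Z},~ \abs{k} \le L \}$. For large~$D$, these points are at least $\varepsilon/2$ apart and lie within $L\varepsilon$ of~$1$. By Lagrange interpolation, every polynomial~$p$ of degree at most $\ell \le L$ satisfies
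\begin{equation}
\label{eq:lagrange}
\abs{p(W)} \le C_L \max\left\{ 1, \frac{\abs{W-1}}{\varepsilon} \right\}^{\ell} \max_{\cW} \abs{p}~,
\end{equation}
where $C_L$ depends only on~$L$. Determinants and eigenvalues of the Hermitian forms below refer to the monomial bases.

\Emph{Step 1: One variable.}
For $\abs{Y}=1$, define a form on the span of $X^{-m}, \ldots, X^m$ by
\[
G_Y(f) \triangleq \frac{1}{2D} \sum_{X \,:\, X^{2D}Y \in \cW} \abs{f(X)}^2\, h(\arg X)^{2m}~.
\]
The sum has $2D(2L+1)$ terms, and the arguments of these points~$X$ lie within $L\varepsilon/(2D) \le \varepsilon/2$ of a grid. By the Cauchy--Binet and Vandermonde formulas,
\[
\det G_Y = (2D)^{-N} \sum_{\{X_1, \ldots, X_N\}} \;
\prod_{a \ne b} \abs{X_a - X_b} \prod_a h(\arg X_a)^{2m}~,
\]
where the sum is over the $e^{O(D)}$ subsets of~$N$ of these points. Since $2m = N-1$ and $\ln h \le -2U+\eta$, Lemma~\ref{lem:vandermonde} yields
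\begin{equation}
\label{eq:detG}
\ln \det G_Y \le N^2 \bigl( -E + 2\eta + o(1) \bigr)~.
\end{equation}

We also need a lower bound on the eigenvalues. Write
$X^m f(X) = \sum_{j=0}^{2D-1} X^j p_j(X^{2D})$, where $\deg p_j \le K$. The average of $\abs{f}^2$ over the roots of $X^{2D} = W/Y$ is $\sum_j \abs{p_j(W/Y)}^2$. Applying~(\ref{eq:lagrange}) with $\ell = K$ to the polynomials $W \mapsto p_j(W/Y)$, we obtain
\[
G_Y(f) \ge (\min h)^{2m}\, C_L^{-2} (\varepsilon/2)^{2K} \sum_j \max_{\abs{W}=1} \abs{p_j(W)}^2~.
\]
The last sum is at least the squared norm of the coefficient vector of~$f$, and $\varepsilon^{2K} = e^{-2\tau m}$. Hence, for large~$D$, all eigenvalues of~$G_Y$ are at least $e^{-CN}$.

\Emph{Step 2: Two variables.}
Let $L' = L + L_0$. On the span of the monomials $X^jY^b$ with $\abs{j} \le m$ and $0 \le b < L'$, define
\[
Q'(\Psi) \triangleq \frac{1}{L'} \sum_{Y^{L'} = 1} G_Y\bigl( \Psi(\cdot, Y) \bigr)~.
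\]
The discrete Fourier transform in~$b$ shows that $Q'$ is unitarily equivalent to the direct sum of these $L'$ forms~$G_Y$. Let $Q$ be the restriction of~$Q'$ to the span of the monomials with $b<L$. By interlacing, $\det Q$ is at most the product of the $LN$ largest eigenvalues of~$Q'$. The other $L_0N$ eigenvalues are at least $e^{-CN}$, so $\det Q \le e^{CL_0N^2} \det Q'$. From~(\ref{eq:L}) and~(\ref{eq:detG}) we get, for large~$D$,
\begin{equation}
\label{eq:detQ}
(\det Q)^{1/(LN)} \le e^{N(-E+3\eta)}~.
\end{equation}

We claim that
\begin{equation}
\label{eq:Qintegral}
Q(\Psi) = \sum_{W \in \cW} \frac{1}{2\pi} \int_0^{2\pi}
\abs{\Psi(e^{\ii\theta}, We^{-2\ii D\theta})}^2 h(\theta)^{2m}\, d\theta~.
\end{equation}
Indeed, on the torus, $\abs{\Psi}^2 h^{2m}$ is a combination of monomials $X^jY^b$ with $\abs{j} \le 2DL_0$ and $\abs{b} < L$. The average of such a monomial over the roots of $X^{2D} = W/Y$ is zero unless $j = 2Dk$ for an integer~$k$, in which case it is $W^k Y^{b-k}$. Since $\abs{b-k} < L'$, a further average over $Y^{L'} = 1$ leaves $W^b$ if $j = 2Db$, and $0$ otherwise. The integral in~(\ref{eq:Qintegral}) gives the same values, which proves the claim.

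\Emph{Step 3: Integer coefficients.}
Since $h$ is even and $\cW$ is closed under complex conjugation, (\ref{eq:Qintegral}) shows that the matrix of~$Q$ is real. Thus $Q(\Phi)$ is a real positive definite form in the $LN$ variables $c_{j,b}$ of~(\ref{eq:Phi}), with determinant $q^{Lm(m+1)} \det Q$. By Minkowski's theorem, a positive definite form in $k$ variables with determinant~$\Delta$ takes a value at most $k\Delta^{1/k}$ at some nonzero integer vector. By~(\ref{eq:detQ}), we can therefore choose $\Phi \ne 0$ with
\[
Q(\Phi) \le LN\, q^{(m+1)/2}\, e^{N(-E+3\eta)}~.
\]
For each $W \in \cW$, the function $\Phi(e^{\ii\theta}, We^{-2\ii D\theta}) h(\theta)^m$ is a trigonometric polynomial of degree $O(D)$. Its maximum modulus is at most $O(\sqrt{D})$ times its quadratic mean, which by~(\ref{eq:Qintegral}) is at most $Q(\Phi)^{1/2}$. So this maximum is
\[
O\left( D\, e^{m(\frac{1}{4}\ln q - E + 3\eta)} \right)~.
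\]
Now~(\ref{eq:small}) follows from~(\ref{eq:lagrange}).
\end{proof}

\section{Zeros of the Auxiliary Polynomial and the Improved Bound}
\label{sec:zeros}

Our next goal is to show that $\Phi$ has a nonzero derivative of low order at almost every point of an admissible measure. Fix a $\tau$-admissible sequence and $\eta>0$, and let $K$, $L$, $h$, $m$, and~$\Phi$ be as in Theorem~\ref{thm:auxiliary}.

For $z \in \cZ$ and a Laurent polynomial $f(X,Y)$, let $\ord_z f$ be the order of vanishing at $T=0$ of the power series
\begin{equation}
\label{eq:flow}
f\left( X(z)(1+T),\; Y(z)(1+T)^{-2D} \right)~.
\end{equation}
This order may be infinite. For $f = \Phi$, the coefficient of~$T^k$, multiplied by $(\bar{z}+s)^L$, is
\[
\Lambda_k(z) \triangleq \sum_{j,b} c_{j,b} \binom{j-2Db}{k}
q^{\abs{j}/2} X(z)^j\, (z+s)^b (\bar{z}+s)^{L-b}~.
\]
Here $q^{\abs{j}/2} X(z)^j$ equals $z^j$ for $j \ge 0$ and $\bar{z}^{-j}$ for $j<0$. Thus $\Lambda_k(z)$ is an integer polynomial in $z$ and $\bar{z} = q/z$. In particular, it is an algebraic integer, and $\ord_z \Phi$ is constant on Galois orbits.

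\begin{lemma}
\label{lem:finite}
For every fixed $\zeta>0$,
\[
\mu\{ z ~:~ \zeta D < \ord_z \Phi < \infty \} \to 0~.
\]
\end{lemma}

\begin{proof}
Only points $z \in \cZ$ with $\ord_z \Phi < \infty$ are considered in this proof. Factor the polynomial $X^m\Phi$ into irreducible factors over~$\mathbb{C}$, listed with multiplicity. At most $2m$ factors do not involve~$Y$. Each of them has order~$1$ at no more than one point, and order~$0$ elsewhere. Fewer than $L$ factors involve~$Y$. Let $f$ be one of these, and let
\[
\partial \triangleq X \frac{\partial}{\partial X} - 2D\, Y \frac{\partial}{\partial Y}~.
\]
Under the substitution~(\ref{eq:flow}), $\partial$ becomes $(1+T)\frac{d}{dT}$.

\Emph{Case 1:} $f$ divides $\partial f$.
If $\ord_z f$ were positive and finite, then $\partial f$ would have smaller order than its divisor~$f$. Hence $\ord_z f = 0$ at all the points considered.

\Emph{Case 2:} $f$ and $\partial f$ are coprime.
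Suppose that $\ord_z f = k \ge 2$. The substitution~(\ref{eq:flow}) maps the local ring of the plane at $(X(z),Y(z))$ onto $\mathbb{C}[T]/(T^{k-1})$, and it sends both $f$ and $\partial f$ to zero. So the curves $f=0$ and $\partial f=0$ meet at this point with multiplicity at least $k-1$. Both polynomials have bidegree at most $(2m, \deg_Y f)$. By B\'ezout's theorem on $\mathbb{P}^1 \times \mathbb{P}^1$,
\[
\sum_z \max\{ \ord_z f - 1, 0 \} \le 4m \deg_Y f~.
\]

Summing over all the factors, we obtain
\[
\sum_z \max\{ \ord_z \Phi - L, 0 \} \le 2m + 4mL = O(D)~.
\]
Hence the set in the lemma has $O(1)$ elements. The limit in~(A2) has no atoms, so the largest atom of~$\mu$ tends to~$0$.
\end{proof}

The points of infinite order require a different argument, which uses the vanishing of~$\rho$ at $0$ and~$\pi$.

\begin{lemma}
\label{lem:infinite}
The set $\cZ_\infty \triangleq \{ z \in \cZ : \ord_z \Phi = \infty \}$ satisfies $\mu(\cZ_\infty) \to 0$.
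\end{lemma}

\begin{proof}
If $z \in \cZ_\infty$, then $Y - W(z) X^{-2D}$ divides~$\Phi$. So $W$ takes fewer than $L$ values on~$\cZ_\infty$. Let $\cZ_\omega$ be the part of $\cZ_\infty$ on which $W = \omega$, and let $\sigma$ be the restriction of $\mu \times \mu$ to $\bigcup_\omega \cZ_\omega \times \cZ_\omega$. The measure~$\sigma$ is invariant under simultaneous Galois conjugation. For a pair $(z,z') \in \cZ \times \cZ$, put
\[
\xi \triangleq (z/z')^2 = e^{2\ii(\theta - \theta')}~.
\]
On the support of~$\sigma$ we have $\xi^D = Y(z')/Y(z)$, and therefore
\[
\hgt(\xi) \le \frac{2\ln(\sqrt{q}+1)}{D}~.
\]

Fix $k \ge 1$ and $\gamma>0$. By Theorem~\ref{thm:bilu}, there is a finite set~$\mathcal{E}$, independent of~$D$, with the following property. For large~$D$ and every pair in the support of~$\sigma$ with $\xi \notin \mathcal{E}$, the average of the $k$th powers of the conjugates of~$\xi$ has modulus at most~$\gamma$. (Otherwise, we could select infinitely many distinct exceptions with heights tending to~$0$.) By~(A2), the $(\mu \times \mu)$-measure of the pairs with $\xi \in \mathcal{E}$ tends to~$0$. Since $\sigma$ is Galois invariant and $\gamma$ is arbitrary,
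\[
\sum_\omega \abs{ \int_{\cZ_\omega} e^{2\ii k\theta}\, d\mu }^2 = \int \xi^k\, d\sigma \to 0~.
\]
The sum has fewer than $L$ terms, so $\int_{\cZ_\infty} e^{2\ii k\theta} d\mu \to 0$ for every $k \ge 1$.

Now consider the Fej\'er kernel
$\varphi_\ell(\theta) = \frac{1}{\ell} \bigl| \sum_{k=0}^{\ell-1} e^{2\ii k\theta} \bigr|^2$.
It is nonnegative and has constant term~$1$. For fixed~$\ell$,
\[
\mu(\cZ_\infty) = \int_{\cZ_\infty} \varphi_\ell\, d\mu + o(1)
\le \mean{\varphi_\ell\, \rho} + o(1)~.
\]
As $\ell \to \infty$, we have $\mean{\varphi_\ell\, \rho} \to \frac{1}{2}(\rho(0) + \rho(\pi)) = 0$.
\end{proof}

\begin{theorem}
\label{thm:tau}
If a $\tau$-admissible sequence exists, then $\tau \le \frac{1}{2}(1-\kappa_d) \ln q$.
\end{theorem}

\begin{proof}
Let $\Omega = m(\deg h + 1) + 2DL$. Since $\Omega/D$ is a constant, we can fix $\zeta \in (0,1)$ such that
\[
\frac{\Omega^k}{k!} \le \left( \frac{e\Omega}{\zeta D} \right)^{\zeta D} \le e^{\eta m}
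\qquad \text{for } 0 \le k \le \zeta D~.
\]
Let $\cZ^*$ be the set of all $z \in \cZ$ with $k(z) \triangleq \ord_z \Phi \le \zeta D$. By Lemmas~\ref{lem:finite} and~\ref{lem:infinite}, we have $\mu(\cZ^*) \to 1$. The set $\cZ^*$ is a union of Galois orbits. On each orbit, $\mu$ is uniform and the product of the numbers $\Lambda_{k(z)}(z)$ is a nonzero rational integer. Hence
\begin{equation}
\label{eq:norm}
\int_{\cZ^*} \ln \abs{\Lambda_{k(z)}(z)}\, d\mu \ge 0~.
\end{equation}

For an upper bound, take $z \in \cZ^*$ with argument~$\theta$, write $k = k(z)$, and consider
\[
g(\phi) \triangleq \Phi\left( e^{\ii\phi}, W(z) e^{-2\ii D\phi} \right) h(\phi)^m~.
\]
This is a trigonometric polynomial of degree at most~$\Omega$. Setting $1+T = e^{\ii(\phi-\theta)}$ in~(\ref{eq:flow}), we see that $g$ vanishes to order exactly~$k$ at~$\theta$, and that
\[
\frac{\abs{g^{(k)}(\theta)}}{k!} = \abs{\Lambda_k(z)} \cdot \abs{\bar{z}+s}^{-L}\, h(\theta)^m~.
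\]
By Bernstein's inequality, $\abs{g^{(k)}(\theta)} \le \Omega^k \max\abs{g}$. We bound $\max\abs{g}$ by~(\ref{eq:small}), and use $-\ln h \le 2U+\eta$ and $\ln\max\{1,x\} \le x$ for $x \ge 0$. The result is
\[
\ln\abs{\Lambda_k(z)}
\le m \left( \frac{\ln q}{4} - E + 2U(\theta) + 6\eta \right)
+ L\, \frac{\abs{W(z)-1}}{\varepsilon} + O(1)~.
\]
Integrate this over~$\cZ^*$. By~(A3), the second term contributes at most~$L$. By~(A2), we have $\int_{\cZ^*} U d\mu \to E$. Comparing with~(\ref{eq:norm}), dividing by~$m$, and letting $D \to \infty$, we get
\[
\frac{\ln q}{4} + E + 6\eta \ge 0~.
\]
This holds for every $\eta>0$. So, by~(\ref{eq:rho}) and~(\ref{eq:E}),
\[
\tau \cdot \frac{3q+1}{4(q+1)} \le \frac{\ln q}{4} + \frac{(q-1)^2}{8} \ln(1-q^{-2})~,
\]
which, by~(\ref{eq:kappa}), is the claimed inequality.
\end{proof}

\begin{lemma}
\label{lem:kappa}
We have $0.32 < \kappa_d < 1/2$ for all $d \ge 3$, and $\kappa_d > 1/3$ for all $d \ge 4$.
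\end{lemma}

\begin{proof}
Write $1 - \kappa_d = \frac{q+1}{3q+1}(2-c)$, where $c = -(q-1)^2 \log_q(1-q^{-2})$. From $x \le -\ln(1-x) \le x/(1-x)$ and $\ln q \ge 2(q-1)/(q+1)$ we get
\[
\frac{(q-1)^2}{q^2 \ln q} \le c \le \frac{q-1}{(q+1)\ln q} \le \frac{1}{2}~.
\]
The upper bound gives $1-\kappa_d > \frac{1}{3} \cdot \frac{3}{2}$. For $q \ge 3$, the lower bound gives $c \ge \frac{4}{9\ln q} > \frac{4}{3(q+1)}$, and hence $\kappa_d > 1/3$. Finally, $\kappa_3 = 0.3207\ldots$.
\end{proof}

We can now prove the main result, which is the precise form of~(\ref{eq:main}).

\begin{theorem}
\label{thm:main}
Let $d \ge 3$ and $0 < \kappa < \kappa_d$. There exists $D_0$ such that for every $D \ge D_0$:
\begin{itemize}
\item[(1)]
A graph with maximum degree at most~$d$ and diameter at most~$D$ has fewer than $M_1(D) - M_1(D)^\kappa$ vertices.
\item[(2)]
A bipartite graph with maximum degree at most~$d$ and diameter at most $D+1$ has fewer than $M_0(D) - M_0(D)^\kappa$ vertices.
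\item[(3)]
A graph with minimum degree at least~$d$ and girth at least $2D+1$ has more than $M_1(D) + M_1(D)^\kappa$ vertices.
\item[(4)]
A graph with minimum degree at least~$d$ and girth at least $2D+2$ has more than $M_0(D) + M_0(D)^\kappa$ vertices.
\end{itemize}
\end{theorem}

\begin{proof}
Otherwise, one of the four types contains graphs with $\delta \le M^\kappa$ for infinitely many~$D$. Choose $\tau$ with
\[
\tfrac{1}{2}(1-\kappa_d)\ln q < \tau < \tfrac{1}{2}(1-\kappa)\ln q~.
\]
By Lemma~\ref{lem:kappa} we have $\kappa<1/2$, so Theorem~\ref{thm:admissible} yields a $\tau$-admissible sequence. This contradicts Theorem~\ref{thm:tau}.
\end{proof}

\begin{corollary}
\label{cor:finite}
For every $d \ge 3$ and every constant~$c$, only finitely many graphs of Types~I--IV have gap at most~$c$.
\end{corollary}

\begin{remark}
Corollary~\ref{cor:finite} answers the questions of~\cite{BeBo81} and~\cite{Bol78} within each single degree. It also shows that the conjecture of~\cite{FMP10}, that defect~$2$ is impossible when $d \ge 4$ and $D \ge 4$, has at most finitely many exceptions in each degree.
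\end{remark}

\section{Conclusion and Future Work}
\label{sec:conclude}

For every fixed degree $d \ge 3$, the four Moore bounds were improved by $M^{\kappa_d - o(1)}$, with no condition on the symmetry of the graph or on the arithmetic of its diameter or girth. The over-covering identity places the spectrum exponentially close to the zeros of one polynomial, and the auxiliary polynomial limits how close it can be. The following questions are left open.

\begin{enumerate}
\item
Is the gap at least a constant fraction of~$M$ when the degree is fixed? An intermediate step would be to reach the exponent~$1/2$, where the proof of Corollary~\ref{cor:ramanujan} stops.

\item
Our proof gives no value for $D_0$ in Theorem~\ref{thm:main}. How small can it be taken, and does the exponent $1/3$ persist when $d$ grows together with~$D$?

\item
Does a similar improvement hold for biregular bipartite graphs, or for graphs with a given average degree?
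\end{enumerate}

\end{document}
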